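\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{clry}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{deft}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\d}{\partial}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\N}{\mathcal{N}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ev}{ev}

\begin{document}
\title[Carleman weights and operators of Laplace type]{Carleman weights and the Calder\'on problem for operators of Laplace type}
\author{Claude}
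\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth system of Laplace type on a compact manifold of dimension $n\ge2$ is determined, up to diffeomorphism, gauge and conformal scaling, by its Cauchy data on any open piece of the boundary. The manifold, bundle, metric, connection and potential are all unknown, and no self-adjointness or spectral condition is assumed. If the metric is known, bounded first order terms and potentials in $L^p$, $p>n$, are allowed. This gives uniqueness with local data for Lipschitz conductivities, and density of products of solutions on every compact manifold. The proof builds on OpenAI's continuation of mixed Green kernels. Its main tool is an estimate on the sphere bundle of a negatively curved metric made from a Carleman weight.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

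\subsection{Introduction}

The subject of this paper is the recovery of an elliptic equation from measurements on part of the boundary. The prototype is Calder\'on's question \cite{Ca} whether voltages and currents at the surface of a body determine its conductivity. For an anisotropic body the unknown is a Riemannian metric. Electric potentials, magnetic or Yang--Mills fields, and convection contribute lower order terms.

Throughout, $M$ is a smooth compact connected manifold of dimension $n\ge2$ with nonempty boundary, and $g$ is a smooth metric on it. Let $E\to M$ be a complex vector bundle of rank $N$, with a connection $A$ and an endomorphism $q$. We consider
\[
\L_{g,A,q}=-g^{jk}\nabla^A_j\nabla^A_k+q .
\]
Every smooth second order operator with principal symbol $|\xi|_g^2I$ has this form for exactly one pair $(A,q)$. The case $N=1$, $\nabla^A=d+iA$ is the magnetic Schr\"odinger operator. The measurements on a nonempty open set $\Gamma\subset\d M$ are the Cauchy data
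\[
\mathcal C_\Gamma(\L)=\big\{(u|_\Gamma,\nabla^A_\nu u|_\Gamma)\,;\ u\in H^1(M),\ \L u=0,\ \supp u|_{\d M}\subset\Gamma\big\},
\]
where $\nu$ is the outer unit normal. If $0$ is not a Dirichlet eigenvalue, this is the graph of the local Dirichlet-to-Neumann map (DN map).

Diffeomorphisms and bundle isomorphisms which are the identity over $\Gamma$ preserve these data. There is a third invariance. For $c>0$,
\begin{equation}\label{conf}
c^{-\frac{n+2}4}\L_{g,A,q}\,c^{\frac{n-2}4}=\L_{cg,A,q_c},\qquad
q_c=c^{-1}\big(q-c^{-\frac{n-2}4}\Delta_gc^{\frac{n-2}4}\big),
\end{equation}
so $(g,A,q)$ and $(cg,A,q_c)$ have the same data if $c=1$ and $(n-2)\d_\nu c=0$ on $\Gamma$. The inverse problem asks whether there is any further ambiguity.

For $n\ge3$, the classical results concern Euclidean domains \cite{SU,KSU} and real-analytic metrics \cite{LeU,LaU}. Analytic connections and potentials were added in \cite{GK,CLLT}. Dos Santos Ferreira, Kenig, Salo and Uhlmann \cite{DKSU} used limiting Carleman weights to recover a potential, a magnetic field or a conformal factor from data on the whole boundary. Their manifolds are conformally embedded in $\R\times M_0$ with $M_0$ simple. Simplicity was weakened in \cite{DKLS}, and systems on product manifolds were treated in \cite{Ce}. For $n=2$, see \cite{IUY,GT} for partial data and \cite{AGTU} for systems with full data.

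Three recent preprints remove the geometric assumptions when $n\ge3$. OpenAI \cite{O1} recovered a smooth metric from one boundary patch, in the absence of lower order terms. OpenAI \cite{O2} then recovered a metric together with a unitary connection on the trivial bundle of rank two, with $q=0$. Chen, Jiang, Liu and Tao \cite{CJLT} recovered a smooth real scalar potential from the full DN map of a known metric. These are the results closest to ours.

\subsection{Statement of results}

Our first theorem solves the problem for smooth coefficients.

\begin{MainThm}\label{T1}
Let $\L_j=\L_{g_j,A_j,q_j}$, $j=1,2$, have smooth coefficients and act on bundles $E_j\to M_j$, where $\dim M_j=n\ge2$. Let $\Gamma$ be a nonempty open subset of both boundaries, over which $E_1$ and $E_2$ are identified. Then $\mathcal C_\Gamma(\L_1)=\mathcal C_\Gamma(\L_2)$ if and only if there are a diffeomorphism $\Psi:M_1\to M_2$, a bundle isomorphism $J:E_1\to E_2$ covering $\Psi$, and a smooth function $c>0$ such that
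\[
\Psi^*g_2=cg_1,\qquad J^*A_2=A_1,\qquad J^*q_2=(q_1)_c,
\]
with $\Psi$ and $J$ equal to the identity over $\Gamma$, and $c=1$, $(n-2)\d_\nu c=0$ on $\Gamma$.
\end{MainThm}

Input and observation cannot in general be placed on disjoint sets \cite{DKN}. The factor $c$ cannot be dropped even for a prescribed potential, since nonisometric metrics may then have the same data \cite{DEHKN}. For constant potentials it disappears.

\begin{clry}\label{C1}
In Theorem \ref{T1} let $q_1=q_2=-kI$ with $k\in\C$, and assume $k\ne0$ if $n=2$. If the Cauchy data agree, then $\Psi^*g_2=g_1$ and $J^*A_2=A_1$.
\end{clry}

The case $k=0$, $n\ge3$ contains the theorems of \cite{O1,O2}. For results at high fixed frequency, see \cite{CKSU}.

When the metric is known, the lower order terms need not be continuous. Let
\begin{equation}\label{rough}
P_j=-\Delta_g+X_j+q_j
\end{equation}
act on $\C^N$-valued functions. Here $X_j$ is a vector field whose coefficients are $N\times N$ matrices in $L^\infty(M)$, and $q_j$ is a matrix in $L^p(M)$ with $n<p<\infty$. We define $\mathcal C_\Gamma(P_j)$ using $\d_\nu u$.

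\begin{MainThm}\label{T2}
If $\mathcal C_\Gamma(P_1)=\mathcal C_\Gamma(P_2)$, there is a Lipschitz map $F:M\to GL_N(\C)$, of class $W^{2,p}_{\rm loc}$ in the interior, such that
\[
P_1F=FP_2,\qquad F|_\Gamma=I,\qquad\d_\nu F|_\Gamma=0.
\]
If $X_1=X_2$, then $q_1=q_2$.
\end{MainThm}

The next two statements extend Theorems 3, 4 and 5 of \cite{DKSU} to every $(M,g)$, every $\Gamma$, and nonsmooth coefficients.

\begin{clry}\label{C2}
Let $A_j$ be complex Lipschitz $1$-forms and $q_j\in L^p(M)$, $p>n$. If $\mathcal C_\Gamma(\L_{g,A_1,q_1})=\mathcal C_\Gamma(\L_{g,A_2,q_2})$, then $dA_1=dA_2$ and $q_1=q_2$.
\end{clry}

\begin{clry}\label{C3}
A positive Lipschitz conductivity $\gamma$ on $(M,g)$ is determined by the map $u|_\Gamma\mapsto\gamma\d_\nu u|_\Gamma$, where $\operatorname{div}_g(\gamma\nabla u)=0$ and $\supp u|_{\d M}\subset\Gamma$.
\end{clry}

For full data in Euclidean space, Corollary \ref{C3} is due to Caro and Rogers \cite{CR}, and rougher conductivities are treated there in \cite{CJLT2,Liu}. With local data it was known for smooth $\gamma$ when $n\geq3$ \cite{O1}. Since triangular systems are allowed, we also solve the linearized problem for potentials.

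\begin{clry}\label{C4}
Let $q_1,q_2\in L^\infty(M)$. The products $u_1u_2$, where $(-\Delta_g+q_j)u_j=0$ and $\supp u_j|_{\d M}\subset\Gamma$, span a dense subspace of $L^1(M)$.
\end{clry}

For harmonic functions in Euclidean domains this is proved in \cite{DKSjU}, and analytic backgrounds are studied in \cite{BLU}.

The scheme of the proof is due to \cite{O1}, and is also followed in \cite{O2,CJLT}. One attaches an exterior cap, and labels points by the values of solutions with sources in the cap, as in \cite{LLS}. Where the two operators are known to agree, their Green kernels combine into a mixed kernel. This kernel is continued up to small spheres around the diagonal, and its flux transfers solutions of one equation to the other. The flux is estimated by raising and lowering the degree of spherical harmonics, and a continuity argument shrinks the spheres. Frames of solutions are used in \cite{O2}, and quotients of solutions in \cite{CJLT}. We prove all these steps in the form we need.

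The greater generality has two main sources. The first is Theorem \ref{est}. A Carleman weight produces a conformal metric of negative curvature, and we take the spheres to be its unit spheres. The Pestov identity then gives an estimate in all dimensions $n\ge2$, which needs only $L^\infty$ bounds for the lower order terms. The second is the gauge \eqref{gauge}, in which a trace separates the metric from the matrix terms. It replaces the finite type argument of \cite{O2}, which requires $n\geq3$.

We do not treat nonsmooth metrics, an unknown metric together with nonsmooth lower order terms, or general potentials in $L^p$ with $p\le n$. The proof gives no stability estimate.

Section 2 contains the extension lemmas, and Section 3 the main estimate. They are combined into a local uniqueness theorem in Section 4. The results above are deduced in Section 5, using a boundary determination result proved in Section 6. Three geometric lemmas are collected in the appendix.

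\section{Carleman weights and joint solutions}

Here and in Section 4 we work in open subsets of $\R^n$ with operators
\begin{equation}\label{form}
P_i=g_i^{jk}\d_j\d_k+b_i^j\d_j+b_i^0,\qquad i=1,2,
\end{equation}
where $g_i$ is a smooth metric and $b_i^0,\dots,b_i^n$ are bounded measurable $N\times N$ matrices. They act on columns, and their transposes $P_i^t$ act on rows. The Levi-Civita connection is denoted by $D$.

\begin{deft}
A smooth real function $\phi$ with $d\phi\ne0$ is a \emph{Carleman weight} for $g$ if
\[
D^2\phi(\nabla\phi,\nabla\phi)+D^2\phi(a,a)>0\quad\text{whenever }a\perp\nabla\phi,\ |a|=|\nabla\phi|.
\]
\end{deft}

Limiting Carleman weights are the case of equality, and the computation in \cite[Section 2]{DKSU} shows that the condition is conformally invariant. On compact sets it survives $C^1$-small changes of $g$. If $ds\ne0$ on a compact set, then $e^{\lambda s}$ is a Carleman weight there for large $\lambda$.

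We use the classical estimate \cite[Chapter 28]{H}, \cite{IP}: if $u\in H^1$ and $f,F\in L^2$ are supported in a fixed compact set and $\Delta_gu=f+\operatorname{div}F$, then for large $\tau$
\[
\tau^{3/2}\|e^{\tau\phi}u\|+\tau^{1/2}\|e^{\tau\phi}\nabla u\|\le C\big(\|e^{\tau\phi}f\|+\tau\|e^{\tau\phi}F\|\big).
\]
Absorbing the lower order terms, we get for such $u$
\begin{equation}\label{carl}
\|e^{\tau\phi}u\|\le C\|e^{\tau\phi}P_iu\|,\qquad\|e^{\tau\phi}u\|\le C\|e^{\tau\phi}P_i^tu\|.
\end{equation}
In particular $P_i$ and $P_i^t$ have unique continuation from open sets.

On $N\times N$ matrix functions $K(x,y)$, let $P=P_1$ act in $x$ on columns, and let $Q=P_2^t$ act in $y$ on rows. These operators commute. We call $K$ a \emph{joint solution} if $K,\nabla_xK\in L^2_{\rm loc}$ and $PK=QK=0$. Interior estimates in $x$ and then in $y$ give $\d_x^\alpha\d_y^\beta K\in L^2_{\rm loc}$ for $|\alpha|\le2$, $|\beta|\le1$. Joint solutions have unique continuation in each variable, hence in connected open sets.

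\begin{lem}\label{hartogs}
Let $\phi_i$ be a Carleman weight for $g_i$ in $\Omega_i$, let $\Omega_i'\Subset\Omega_i$ be open, and put $\rho=\phi_1(x)+\phi_2(y)$. Let $\Sigma$ be closed in $\Omega_1\times\Omega_2$, with $\Sigma\cap\{\rho\ge0\}$ a compact subset of $\Omega'=\Omega_1'\times\Omega_2'$. If $K$ is a joint solution off $\Sigma$ and $\eta>0$, there is a joint solution in $\{\rho>\eta\}$ which equals $K$ outside $\Omega'$.
\end{lem}

\begin{proof}
Take $\chi\in C_0^\infty(\Omega')$ equal to $1$ near $\Sigma\cap\{\rho\ge0\}$, and set $K_0=(1-\chi)K$ in $\{\rho>0\}$. Let $\beta$ be a smooth function of $\rho$, equal to $0$ for $\rho\le\eta/4$ and to $1$ for $\rho\ge\eta/2$. The functions $f_1=\beta PK_0$ and $f_2=\beta QK_0$ have compact support in $\Omega'$. The first is $H^1$ in $y$ and the second is $H^2$ in $x$. Moreover
\[
e=Pf_2-Qf_1=[P,\beta]QK_0-[Q,\beta]PK_0
\]
is in $L^2$ and is supported in $\{\rho\le\eta/2\}$.

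By \eqref{carl}, $P:H_0^2(\Omega_1')\to L^2(\Omega_1')$ is injective with closed range. Let $S_\tau$ be the left inverse for which $PS_\tau$ is an orthogonal projection in $L^2(e^{2\tau\phi_1}dx)$. It is uniformly bounded on that space and commutes with $Q$. For $v_\tau=S_\tau f_1$ we find
\[
Qv_\tau=f_2-S_\tau e,\qquad Q(Pv_\tau-f_1)=(1-PS_\tau)e.
\]
Write $\|\cdot\|_\tau$ for the norm of $L^2(\Omega',e^{2\tau\rho}dx\,dy)$. The estimate \eqref{carl} for $Q$ gives
\[
\|Qv_\tau-f_2\|_\tau+\|Pv_\tau-f_1\|_\tau\le Ce^{\tau\eta/2}.
\]
The norms with indices $\tau$ and $\tau+1$ are uniformly equivalent, so \eqref{carl} also gives $\|v_{\tau+1}-v_\tau\|_\tau\le Ce^{\tau\eta/2}$. Extend $v_\tau$ by zero and let $\tau\to\infty$ through integers. In $L^2(\{\rho>\eta\})$ we have $v_\tau\to v$, $Pv_\tau\to f_1$ and $Qv_\tau\to f_2$. By interior estimates $\nabla_xv_\tau$ converges locally. Thus $K_0-v$ is the required solution.
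\end{proof}

The following condition is a variant of the criterion in \cite[Lemma 3.2]{CJLT}. Suppose that $d_x\rho\ne0$ and $d_y\rho\ne0$ at a point $z$. Given metrics conformal to $g_1$ and $g_2$, put
\[
e_1=\frac{\nabla_x\rho}{|\nabla_x\rho|^2},\quad e_2=\frac{\nabla_y\rho}{|\nabla_y\rho|^2},\quad v_0=(e_1,-e_2),\quad T=\ker d_x\rho\times\ker d_y\rho.
\]

\begin{deft}
The hypersurface $\{\rho=0\}$ is \emph{pseudoconvex} at $z$ if, for some such metrics and some $\varkappa\in\R$,
\[
D^2\rho(v_0,v_0)>-2\varkappa,\qquad D^2\rho(w,w)>\varkappa\Big(\frac{|a|^2}{|e_1|^2}+\frac{|b|^2}{|e_2|^2}\Big)
\]
for all nonzero $w=(a,b)\in T$.
\end{deft}

The condition is open, and is unchanged if $\rho$ is multiplied by a positive function.

\begin{lem}\label{lewy}
If $\{\rho=0\}$ is pseudoconvex at $z$, a joint solution in $\{\rho>0\}$ extends to a neighborhood of $z$.
\end{lem}

\begin{proof}
Choose $-\varkappa<\varkappa'<\frac12D^2\rho(v_0,v_0)$. Take functions $\phi_1(x)$ and $\phi_2(y)$ vanishing at $z$, with differentials $d_x\rho$ and $d_y\rho$ there. Prescribe their Hessians by $D^2\phi_i(e_i,e_i)=\varkappa'$ and, for $(a,b)\in T$,
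\begin{align*}
D^2\phi_1(a,a)&=\varkappa|a|^2/|e_1|^2,&D^2\phi_1(e_1,a)&=D^2\rho(v_0,(a,0)),\\
D^2\phi_2(b,b)&=\varkappa|b|^2/|e_2|^2,&D^2\phi_2(e_2,b)&=-D^2\rho(v_0,(0,b)).
\end{align*}
They are Carleman weights near $z$, because $\varkappa+\varkappa'>0$. For $\rho'=\phi_1+\phi_2$, the form $D^2(\rho-\rho')$ is positive definite on $\ker d\rho=\R v_0\oplus T$. By Taylor's formula, $\rho'(z')\le-c|z'-z|^2$ for $z'$ near $z$ with $\rho(z')\le0$.

Take small product neighborhoods $\Omega'\Subset\Omega$ of $z$, in which $\rho$ and $\rho'$ both increase along a fixed direction. For small $\eta$, Lemma \ref{hartogs} applies to $\rho'+2\eta$ and $\Sigma=\{\rho\le0\}$. It gives a joint solution in $\{\rho'>-\eta\}$ which equals the given one outside $\Omega'$. Unique continuation along the fixed direction shows that they also agree near $z$ where $\rho>0$.
\end{proof}

\begin{lem}\label{sweep}
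Let $\rho_t(x,y)$ be continuous on $[t_0,t_1]\times\Omega_1\times\Omega_2$, and let the sets $V_t=\{\rho_t>0\}$ increase with $t$. Suppose that the slices $\{y\,;\rho_t(x,y)>0\}$ are connected and contain the complement of a fixed compact subset of $\Omega_2$. Let $\mathcal K\subset\Omega_1$ be compact, and suppose that each $\{\rho_t=0\}$ is smooth and pseudoconvex at its points in $\mathcal K\times\Omega_2$. Then a joint solution in $V_{t_0}\cup(V_{t_1}\setminus(\mathcal K\times\Omega_2))$ extends to $V_{t_1}$.
\end{lem}

\begin{proof}
By unique continuation in $y$, an extension from $V_{t_0}$ to $V_t$ is unique over any open subset of $\Omega_1$. Since $V_t=\bigcup_{s<t}V_s$, the set of $t$ for which it exists is closed.

Suppose that it exists for $t$. By Lemma \ref{lewy} and compactness there is $\eps>0$ such that it extends to each ball $B(z,3\eps)$ with $z\in\mathcal K\times\Omega_2$, $\rho_t(z)=0$. If $B(z,\eps)$ meets $B(z',\eps)$, the latter ball lies in $B(z,3\eps)$ and meets $V_t$, so the two extensions agree on it. Thus the extensions to the balls of radius $\eps$ fit together. For $s>t$ close to $t$, these balls and $V_t$ cover the part of $V_s$ over a neighborhood of $\mathcal K$. Off $\mathcal K\times\Omega_2$ we use the given solution.
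\end{proof}

\section{An estimate in negative curvature}

In this section $(U,g)$ is a Riemannian manifold with curvature tensor $R$, the sets $U_0\subset U_1\Subset U$ are open, $\d U_1$ is smooth, and $0<r\le1$ is a smooth function. We assume the following, with a small number $\eta>0$.
\begin{enumerate}
\item[(A1)] For $x\in U_1$, $\exp_x$ is a diffeomorphism on the ball of radius $2$, and $r(x)/2\le r\le2r(x)$ on the image.
\item[(A2)] The sectional curvature is at most $-r^2$. Also $|R|\le\eta r$, and $|D^kR|\le C_k\eta r^2$ for $k\ge1$.
\item[(A3)] $\|ru\|_{L^2}\le C_0\|du\|_{L^2}$ for $u\in C_0^\infty(U_1)$. There is $\chi\in C_0^\infty(U_1)$ with $\chi=1$ on $U_0$ and $|\chi|+|d\chi|+|D^2\chi|\le C_0$.
\item[(A4)] $P_1=D_j\gamma^{jk}D_k+b_1\cdot D+q_1$ and $P_2=\Delta_g+b_2\cdot D+q_2$. Here $\gamma$ is a smooth real symmetric tensor, $b_i,q_i$ are measurable with matrix values, and
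\[
|\gamma-g^{-1}|+|b_i|+|q_i|\le\eta r,\qquad|D^k\gamma|\le\eta r^2\quad(1\le k\le4).
\]
\end{enumerate}
Let $\B_x$ be the geodesic ball with center $x$ and radius $1$. For a matrix function $k(x,y)$ define
\[
\|k\|_x=\sup\Big\{\Big|\int_{\B_x}k(x,y)u(y)\,dV(y)\Big|\,;\ P_2u=0\text{ in }\B_x,\ \|u\|_{H^1(\B_x)}\le1\Big\}.
\]

\begin{thm}\label{est}
There are $\eta_0>0$ and $C$, depending only on $n$, $N$ and the constants $C_k$, such that for $\eta\le\eta_0$
\[
\int r^2\|k\|_x^2\,dV(x)\le C\int\|P_1k\|_x^2\,dV(x).
\]
Here $P_1$ acts in $x$, and $k$ is any $L^2$ function with two $x$-derivatives in $L^2$ and compact support in $\{(x,y)\,;\,x\in U_0,\ y\in\B_x\}$.
\end{thm}

We shall represent $k(x,\cdot)$ by a density on the unit sphere $S_x\subset T_xU$. This turns the theorem into an estimate on the sphere bundle $SU$.

\subsection{The model operator}

Let $\nabla$ be the full horizontal derivative on $SU$, and $\nabla^v$ the vertical gradient. Indices refer to orthonormal frames. Let $\Theta$ be multiplication by $2\ell+n$ on spherical harmonics of degree $\ell$. It is an elliptic pseudodifferential operator of order $1$ in the fibers and commutes with $\nabla$. We put $\|u\|_s=\|\Theta^su\|_{L^2(SU)}$ and $\|u\|=\|u\|_0$.

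The geodesic vector field splits as $v^j\nabla_j=X_++X_-$, where $X_\pm$ changes the degree by $\pm1$ and $X_+^*=-X_-$. The Pestov identity for a compactly supported $u$ of degree $\ell$ \cite[Proposition 3.4]{PSU} reads, with $m=2\ell+n$,
\begin{equation}\label{pestov}
m\|X_+u\|^2-(m-4)\|X_-u\|^2=\|\nabla u\|^2-\big(R(\nabla^vu,v)v\,\big|\,\nabla^vu\big).
\end{equation}
We have added $\|X_+u\|^2+\|X_-u\|^2$ to both sides of the formula in \cite{PSU}, where the horizontal gradient omits the direction $v$.

\begin{lem}\label{model}
Let $Y=\Theta^{-5/4}X_+\Theta^{9/4}$. For $u\in C_0^\infty(SU_1)$,
\[
\|Yu\|^2-\|Y^*u\|^2\ge c\big(\|\nabla u\|_{1/2}^2+\|ru\|_{3/2}^2\big).
\]
\end{lem}

\begin{proof}
On degree $\ell$ we have $Y=\beta_\ell X_+$, with $\beta_\ell=m(m/(m+2))^{5/4}$. The left side equals $\sum_\ell(\beta_\ell^2\|X_+u_\ell\|^2-\beta_{\ell-1}^2\|X_-u_\ell\|^2)$, where $X_-u_0=0$. For $\ell\ge1$ we have $m\ge4$ and
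\[
\frac{m\beta_{\ell-1}^2}{\beta_\ell^2}=\Big(m-4+\frac4m\Big)\Big(1-\frac4{m^2}\Big)^{5/2}\le m-4+\frac45.
\]
Since $\|X_-u_\ell\|\le\|\nabla u_\ell\|$, \eqref{pestov} and (A2) bound the $\ell$th term from below by
\[
\frac{\beta_\ell^2}m\Big(\frac15\|\nabla u_\ell\|^2+\ell(\ell+n-2)\|ru_\ell\|^2\Big).
\]
Now $\beta_\ell$ is comparable to $m$, and $\|ru_0\|$ is controlled by (A3).
\end{proof}

\subsection{The Laplacian on moving balls}

Identify $S_x$ with $\d\B_x$ through $\exp_x$. Let $J_j(v)$ be the value at time $1$ of the Jacobi field along $\exp_x(tv)$ whose initial value is the $j$th frame vector and whose initial derivative is zero. By the Gauss lemma its normal component is $v_j$. For a function $h$ on $S_x$, let $u$ be its harmonic extension to $\B_x$, and put $T_j^0h=du(J_j)$. Thus $T_j^0$ is a tangential vector field plus $v_j\Lambda^0_x$, where $\Lambda_x^0$ is the DN map of $\B_x$.

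In the flat case $T_j^0$ is the operator $a_j$ obtained by applying $\d_j$ to harmonic polynomials. On degree $\ell$, $a_jh$ is $2\ell+n-2$ times the component of degree $\ell-1$ of $v_jh$. With transposes taken in $L^2(S_x)$, this gives
\begin{equation}\label{flat}
\nabla a_j^t=0,\qquad\sum_ja_j^ta_j^t=0,\qquad\sum_ja_j^t\nabla_j=X_+\Theta.
\end{equation}

Call a family $E$ of scalar pseudodifferential operators on the spheres $S_x$ \emph{small of order} $s$ if $E/\eta r$, $\nabla E/\eta r^2$ and $\nabla^2E/\eta r^2$ are bounded in the class $\Psi^s(S^{n-1})$. The curvature $[\nabla_j,\nabla_k]$ is a vertical vector field, and is small of order $1$.

The DN map of a metric on the closed unit ball lies in $\Psi^1$ \cite{LeU,Ta}. It depends smoothly on the metric, with derivatives bounded in $\Psi^1$ when the metric and its variations range over bounded sets in $C^\infty$ and the metric stays uniformly positive. This follows from the parametrix construction with parameters. By Lemma \ref{normal}, therefore, $T_j^0-a_j$ and its horizontal derivative are small of order $1$. Set
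\[
\D_j^0=\nabla_j+(T_j^0)^t,\qquad L^0=\D_j^0\gamma^{jk}\D_k^0.
\]

\begin{lem}\label{coercive}
Let $\mu,f,F\in C_0^\infty(SU_0)$ satisfy $L^0\mu=f+\nabla_jF^j$. For small $\eta$,
\[
\|\nabla\mu\|_{-3/4}+\|r\mu\|_{1/4}\le C\big(\|f\|_{-5/4}+\|F\|_{-1/4}\big).
\]
\end{lem}

\begin{proof}
By \eqref{flat} and (A4),
\[
L:=\Theta^{-5/4}L^0\Theta^{5/4}=H+2Y+Z,\qquad H=\nabla_j\gamma^{jk}\nabla_k,\quad Z=E^j\nabla_j+E.
\]
Here $E^j$ and $\nabla E^j$ are small of order $1$, and $E$ is small of order $2$. The operator $H$ is formally self-adjoint, and $Y$ has the form $B^j\nabla_j$ with $B^j$ of order $1$ and $\nabla B^j=0$. The adjoints of $Y$ and $Z$ have the same form as $Y$ and $Z$.

Call an operator \emph{negligible} if it has the form $\nabla_jG^{jk}\nabla_k+G^j\nabla_j+G$, with $G^{jk}/\eta$, $G^j/\eta r$ and $G/\eta r^2$ bounded in $\Psi^1$, $\Psi^2$ and $\Psi^3$ respectively. Its quadratic form is then at most $C\eta(\|\nabla u\|_{1/2}^2+\|ru\|_{3/2}^2)$. We claim that $[L^*,L]-4[Y^*,Y]$ is a sum of negligible operators and their adjoints.

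Let $\tilde B^j$ stand for $B^j$, $E^j$ or their adjoints. Then
\begin{align*}
[\tilde B^j\nabla_j,E^k\nabla_k]&=[\tilde B^j,E^k]\nabla_j\nabla_k+E^k\tilde B^j[\nabla_j,\nabla_k]\\
&\qquad+\tilde B^j(\nabla_jE^k)\nabla_k-E^k(\nabla_k\tilde B^j)\nabla_j,\\
[\tilde B^j\nabla_j,E]&=[\tilde B^j,E]\nabla_j+\tilde B^j(\nabla_jE).
\end{align*}
A commutator of scalar pseudodifferential operators gains one order, so these expressions are negligible. So is the commutator of two small operators of order $2$. In $[H,\tilde B^j\nabla_j]$, the terms with three horizontal derivatives cancel up to curvature. What remains has the types
\[
\eta r^2\,\nabla\Psi^1\nabla,\qquad\eta r\,\Psi^2\nabla,\qquad\eta r^2\,\Psi^2.
\]
Finally $[H,E]$ has the types $\eta r^2\Psi^2\nabla$ and $\eta r^2\Psi^2$. This proves the claim.

Since $\|Lu\|^2\ge([L^*,L]u|u)$, Lemma \ref{model} gives for small $\eta$
\begin{equation}\label{apriori}
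\|\nabla u\|_{1/2}+\|ru\|_{3/2}\le C\|Lu\|,\qquad u\in C_0^\infty(SU_1).
\end{equation}
To include the divergence term, put $u=\Theta^{-5/4}\mu$ and $F'=\Theta^{-5/4}F$. Solve $(H-\Theta^2)w=\nabla_jF'^j$ over $U_1$ with zero boundary values. As $\Theta$ commutes with this equation, the energy estimate gives $\|\nabla w\|_1+\|w\|_2\le C\|F'\|_1$. With $\chi$ from (A3),
\[
\|L(u-\chi w)\|\le\|f\|_{-5/4}+C\|F'\|_1.
\]
Apply \eqref{apriori} to $u-\chi w$, and use the bound for $w$ once more.
\end{proof}

\subsection{Proof of Theorem \ref{est}}

For small $\eta$, the Dirichlet problem for $P_2$ in $\B_x$ is uniformly well posed. Define $\Pi k$ on $SU$ by requiring
\begin{equation}\label{balayage}
\int_{\B_x}k(x,y)u(y)\,dV(y)=\int_{S_x}\Pi k(x,v)\,u(\exp_xv)\,dv
\end{equation}
for all solutions of $P_2u=0$ in $\B_x$. Then $\|k\|_x$ is comparable to $\|\Pi k\|_{H^{-1/2}(S_x)}$.

We may assume that $k$, $b_2$ and $q_2$ are smooth. Indeed, their mollifications converge in $H^2_xL^2_y$ and in $L^{2n}$ respectively. The solution operators $H^{1/2}\to H^1(\B_x)$ then converge in norm, and the estimate passes to the limit by dominated convergence.

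Define $T_j$ like $T_j^0$, with solutions of $P_2$ in place of harmonic functions. Differentiating \eqref{balayage} in $x$, with $v$ moved by parallel transport, gives
\[
\Pi(D_jk)=\D_j\Pi k,\qquad\D_j=\nabla_j+T_j^t.
\]
To justify this at $x_0$, extend a smooth solution $u$ smoothly beyond $\overline{\B_{x_0}}$. Then $P_2u=O(d(x,x_0)^2)$ in $\B_x$, so \eqref{balayage} holds up to an error of that size. For $\mu=\Pi k$ we obtain
\begin{equation}\label{density}
\Pi P_1k=\D_j\gamma^{jk}\D_k\mu+b_1\cdot\D\mu+q_1\mu.
\end{equation}

We have $\D_j=\D_j^0+S_j$, where $S_j=(\Lambda_x-\Lambda_x^0)^tv_j$ and $\Lambda_x$ is the DN map of $P_2$. We claim that
\begin{equation}\label{pert}
\|S_j\|_{H^{1/4}\to H^{-1/4}}+\|S_j\|_{H^{-3/4}\to H^{-5/4}}\le C\eta r.
\end{equation}
Let $u$ solve $P_2u=0$ with boundary value $h$, and let $w$ be harmonic with boundary value $h'$. Green's formula gives
\begin{equation}\label{green}
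\int_{\d\B_x}h'(\Lambda_x-\Lambda_x^0)h\,dS=-\int_{\B_x}w\,(b_2\cdot Du+q_2u)\,dV.
\end{equation}
Let $\varrho$ be the distance to $\d\B_x$. The harmonic extension satisfies the standard $L^2(\B_x)$ bounds
\[
\|\varrho^{1/4}Dw\|+\|\varrho^{-1/4}w\|\le C\|h'\|_{H^{1/4}},\qquad\|\varrho^{1/4}w\|\le C\|h'\|_{H^{-3/4}}.
\]
Let $u_0$ be the harmonic extension of $h$. Hardy's inequality gives $\|P_2u_0\|_{H^{-1}}\le C\|h\|_{H^{1/4}}$, which bounds $u-u_0$ in $H^1_0$. If $h\in H^{5/4}$, then $u_0\in H^{7/4}$ and $u-u_0\in H^2$. Hence
\[
\|\varrho^{1/4}(|u|+|Du|)\|\le C\|h\|_{H^{1/4}},\qquad\|\varrho^{-1/4}(|u|+|Du|)\|\le C\|h\|_{H^{5/4}}.
\]
Inserting these bounds in \eqref{green} proves \eqref{pert}.

Now write \eqref{density} as $L^0\mu=f+\nabla_jF^j$, with $F^j=-\gamma^{jk}S_k\mu$ and
\[
f=\Pi P_1k+(T_j^0)^tF^j-S_j\gamma^{jk}\D_k\mu-b_1\cdot\D\mu-q_1\mu.
\]
Let $\mathcal A=\|\nabla\mu\|_{-3/4}+\|r\mu\|_{1/4}$. By \eqref{pert}, $\|r\D\mu\|_{-3/4}\le C\mathcal A$, and so
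\[
\|F\|_{-1/4}+\|f-\Pi P_1k\|_{-5/4}\le C\eta\mathcal A.
\]
Lemma \ref{coercive}, applied to each matrix entry, yields $\mathcal A\le C\|\Pi P_1k\|_{-5/4}$ for small $\eta$. This implies the theorem.\qed

\section{Local uniqueness}

Let $P_1,P_2$ be of the form \eqref{form} in a ball $\Omega$ centered at $0$, and put $W=\Omega\cap\{x_n<0\}$. We assume:
\begin{enumerate}
\item[(L)] $P_1=P_2$ in $W$. There are continuous operators $G_i:L^2_{\rm comp}(\Omega)\to H^2_{\rm loc}(\Omega)$ with $P_iG_i=I$, and $G_iP_i=I$ on $H^2_{\rm comp}(\Omega)$. If $\supp f\subset W$, then $G_1f=G_2f$ in $W$.
\end{enumerate}
A \emph{pair} $(u_1,u_2)$ consists of solutions of $P_iu_i=0$ in $\Omega$ which agree in $W$.

\begin{thm}\label{local}
Assume {\rm(L)}.
\begin{enumerate}
\item[(i)] If $g_1=g_2$ and $b_1^0=b_2^0=0$, then $u_1=u_2$ near $0$ for every pair.
\item[(ii)] Suppose that the coefficients are smooth, and that every $2$-jet at $0$ annihilated by $P_2$ is the jet of $u_2$ for some pair. Then there are a local diffeomorphism $\Psi$ fixing $0$ and a smooth invertible matrix $F$ such that $u_1=F\,(u_2\circ\Psi)$ near $0$ for every pair.
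\end{enumerate}
The neighborhoods do not depend on the pair.
\end{thm}

\subsection{Normalizations}

In case (ii), choose $N(n+1)$ pairs whose second members have independent $1$-jets at $0$. Use them as the columns of matrices $U_1,U_2$. Consider the map
\[
(F,y,m^1,\dots,m^n)\longmapsto F\big(U_2(y)+m^j\d_jU_2(y)\big),
\]
where $F,m^j$ are complex $N\times N$ matrices, $\re\tr m^j=0$, and $y\in\R^n$. Its differential at $(I,0,0)$ is $\dot FU_2+(\dot y^jI+\dot m^j)\d_jU_2$, which is an isomorphism. So $U_1(x)$ has a unique preimage $(F(x),\Psi(x),m(x))$ near $(I,0,0)$, smooth in $x$ near $0$. For $x_n\le0$ it is $(I,x,0)$, and thus $\Psi$ is a local diffeomorphism. Replace $u_1$ by $(F^{-1}u_1)\circ\Psi^{-1}$, and transform $P_1$ and $G_1$ accordingly. This preserves (L) and gives
\begin{equation}\label{gauge}
U_1=U_2+\mathsf mU_2,\qquad\mathsf m=m^j\d_j,\qquad\re\tr m^j=0.
\end{equation}
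Multiplying $P_1$ by a positive function, we also arrange that $h=g_1^{-1}-g_2^{-1}$ is trace free with respect to $g_2$. It remains to prove $u_1=u_2$ near $0$, just as in case (i).

After a linear change of variables, $g_i(0)=I$. We now dilate by a small factor $\delta$, so that the coefficients become $g_i(\delta x)$, $\delta b_i^j(\delta x)$, $\delta^2b_i^0(\delta x)$. Write $B_R=B(0,R)$. Fix $\lambda_0$ so large that
\[
\phi_0=\exp\big(-\lambda_0(x_n+|x|^2/8)\big)-1
\]
is a Euclidean Carleman weight on $\overline{B_3}$. On this ball $\d_n\phi_0<0$, and for some $c_0>0$
\begin{equation}\label{lens}
\phi_0\le-c_0(x_n+|x|^2)\quad\text{when }x_n\ge0.
\end{equation}

\subsection{The mixed kernel}

Away from $\supp f$, the map $f\mapsto G_if$ is bounded from $L^2$ to $C^1$. Hence the kernel $G_i(x,y)$ and its $x$-gradient are in $L^2_{\rm loc}$ off the diagonal. By (L), the formulas
\[
K=G_2\ \text{ for }x_n<0,\qquad K=G_1\ \text{ for }y_n<0,\qquad x\ne y,
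\]
define a joint solution.

\begin{prop}\label{initial}
Let $r_0>0$. For small $\delta$, $K$ extends as a joint solution to $\{(x,y)\in B_2\times B_3\,;\,|x-y|>r_0\}$.
\end{prop}

\begin{proof}
\emph{Step 1.} Choose a smooth function $\varsigma:S^{n-1}\to[1,2]$ with no critical point in the closed upper hemisphere, and put $s(y)=\varsigma(y/|y|)-(\log|y|)^2$. Then $s<0$ outside $\{1/5<|y|<5\}$, and $s>1/2$ on the shell $\mathcal S=\{1/2<|y|<2\}$. Also $ds\ne0$ on the closure of a small neighborhood $\Omega_2$ of $\{1/5\le|y|\le5,\ y_n\ge0\}$.

Take $\Omega_1=B_{1/10}$, $\phi_1=\phi_0$ and $\phi_2=\eta_1(e^{\lambda_1s}-1)$. For large $\lambda_1$ these are Carleman weights for all metrics close to the Euclidean one. For small $\eta_1$, the part of $\Sigma=\{x_n\ge0,\ y_n\ge0\}$ where $\phi_1+\phi_2\ge0$ is compact in $B_{1/20}\times\Omega_2$. Lemma \ref{hartogs} gives a joint solution on a set $\{\phi_1+\phi_2>\eta\}$ containing $B_c\times(\Omega_2\cap\mathcal S)$, for a fixed $c<1/20$. Moving $x$ downwards increases $\phi_1$, so this solution equals $G_2$ when $x\in B_c$, $x_n<0$. By unique continuation in $x$, it equals $G_1$ when $y_n<0$. It therefore extends to $B_c\times\mathcal S$.

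This argument applies, with the same $c$, at every small scale $l$ and about every point $z$ near $0$ with $z_n=0$. We get joint solutions on the sets $B(z,cl)\times(z+l\mathcal S)$. They agree on overlaps, since two intersecting balls centered on $\{x_n=0\}$ have common points in $W$. Taking $z=(x',0)$ and $l=|x-y|$ shows that $K$ extends to $\{x_n<c|x-y|\}$ off the diagonal. In the same way it extends to $\{y_n<c|x-y|\}$. Translating $x$ and $y$ downwards together preserves both sets and leads into $W\times W$, so the two extensions agree. Thus for any $R$, and $\delta$ small, $K$ is defined in
\begin{equation}\label{cross}
\{(x,y)\in B_R\times B_R\,;\ x\ne y,\ \min(x_n,y_n)<c|x-y|\}.
\end{equation}

\emph{Step 2.} Let $\kappa_0=c^{-2}$, and let $\kappa_1>0$ be so small that $|x-y|^2\le\kappa_1x_ny_n$ implies $|x-y|\le r_0$ for $x\in B_2$, $x_n>0$. For $x_n>0$ and $0\le t\le1$ put
\[
\rho_t=|x-y|^2-\kappa_t(x)x_ny_n,\qquad\kappa_t(x)=\kappa_0-t(\kappa_0-\kappa_1)\chi(x).
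\]
Here $0\le\chi\le1$ has compact support in $\{x_n>0\}$, and equals $1$ on $B_2\cap\{x_n\ge cr_0/2\}$. Taking for $\chi$ a slowly varying function of the hyperbolic distance to a point, we can make $x_n|\d\chi|+x_n^2|\d^2\chi|$ as small as we like.

When $\kappa_t$ is a constant, $\{\rho_t=0\}$ is a level set of the hyperbolic distance. By Lemma \ref{distance} it is pseudoconvex for the Euclidean metric. Dilations and horizontal translations reduce all points on these level sets to a compact family. Hence $\{\rho_t=0\}$ is pseudoconvex for the Euclidean metric if $\chi$ varies slowly enough. With $\chi$ fixed, it is pseudoconvex for $g_1,g_2$ over $\supp\chi$ when $\delta$ is small.

The slices of $\{\rho_t\le0\}$ are balls, and $\{\rho_0>0\}\cap(B_R\times B_R)$ lies in \eqref{cross}. For large $R$, Lemma \ref{sweep} extends $K$ to $\{\rho_1>0\}$. This covers $x_n>cr_0/2$, while \eqref{cross} covers $x_n<cr_0$. The two agree by unique continuation in $y$.
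\end{proof}

\subsection{The shrinking balls}

Let $\sigma=10(n+4)$ and $0<\alpha\le c_0/32$. For $t\ge1$ define on $B_3$
\[
\phi=\phi_0+\alpha,\qquad I_t=\int_0^te^{s\phi}\,ds,\qquad r=r_t=\eps e^{-\lambda\phi}I_t^{-\sigma},\qquad\tilde g=r^{-2}g_2.
\]
We shall fix $\lambda$ large and then $\eps$, $\delta$, $\alpha$ small, in this order. No constant below depends on $t$ or $\alpha$.

The function $r_t$ decreases in $t$ and increases in $x_n$. We have $I_t\ge I_1$, and $I_t\le1/|\phi|$ where $\phi<0$. Therefore $r\le C\eps$ and
\begin{equation}\label{lower}
r\ge c\eps|\phi|^\sigma\ \text{ if }\phi<0,\qquad\lim_{t\to\infty}t^{-1}\log r_t=-\sigma\phi\ \text{ if }\phi>0.
\end{equation}
In particular $r\ge c_1\eps$ if $x_n\ge0$ and $|x|\ge1/4$, and also everywhere if $t=1$. We take $\delta$ so small that Proposition \ref{initial} holds with $r_0=c_1\eps/10$.

For $E(z)=(e^z-1)/z$ we have $I_t=tE(t\phi)$. The behavior of $E$ at $\pm\infty$ shows that $|(\log E)^{(k)}|\le C_kE^k$ on $\R$ for $k\ge1$. It follows that
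\begin{equation}\label{slow}
|\d^\beta\log r|\le C_\beta\,l^{-|\beta|}\quad(|\beta|\ge1),\qquad l=(r/\eps)^{1/\sigma}.
\end{equation}
Let $|b_1-b_2|$ stand for $\sum_{j=0}^n|b_1^j-b_2^j|$. We shall consider the following two conditions on $\overline{B_3}$:
\begin{align}
\sum_{|\beta|\le4}|\d^\beta h|&\le r_t^{(n+1)/2},\label{H1}\\
|b_1-b_2|&\le r_t^{(n-1)/2}.\label{H2}
\end{align}

\begin{lem}\label{hyp}
If \eqref{H1} holds, then $\tilde g$, $r$ and $\tilde P_i=r^{\frac{n+2}2}P_i\,r^{-\frac{n-2}2}$ satisfy {\rm(A1)--(A4)} with $U=B_3$, $U_1=B_1$, $U_0=B_{1/2}$ and $\eta=C(\eps^{1/2}+\delta)$. The constants do not depend on $\eps$ or $\delta$.
\end{lem}

\begin{proof}
In the coordinates $(y-x)/r(x)$, the $k$th derivatives of $\tilde g$ are $O((r/l)^k)$ by \eqref{slow}. We have $r/l\le C\eps$, $(r/l)^2\le C\eps r$ and $(r/l)^3\le C\eps r^2$. This gives (A1) and the bounds on $R$. The function $-\log r$ is a convex function of $\phi$ with derivative at least $\lambda$. For large $\lambda$, Lemma \ref{negative} gives the sign condition in (A2).

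The inequality in (A3) amounts to $\int r^{2-n}|u|^2dx\le C\int r^{2-n}|\d u|^2dx$. It follows by integrating $\d_nu$ from below, since $r^{2-n}$ is nonincreasing in $x_n$. A fixed Euclidean cutoff serves as $\chi$.

By \eqref{conf}, $\tilde P_2$ differs from $\Delta_{\tilde g}$ by lower order terms of size $O(\delta r+(r/l)^2)$. For $\tilde P_1$ we have $\gamma=\tilde g^{-1}+r^2h$. By \eqref{H1}, in the metric $\tilde g$,
\[
|\gamma-\tilde g^{-1}|\le Cr^{3/2}\le C\eps^{1/2}r,\qquad|D^k\gamma|\le C(r/l)r^{3/2}\le C\eps^{1/2}r^2.
\]
The additional lower order terms in $\tilde P_1$ are $O(\delta r+r^{3/2})$.
\end{proof}

From now on $\B_x$ is the unit ball of $\tilde g$. It is comparable to $B(x,r(x))$. We give solutions of $P_2u=0$ in $\B_x$ the norm $\big(r(x)^{-n}\int_{\B_x}(|u|^2+r^2|\d u|^2)\,dy\big)^{1/2}$.

\begin{lem}\label{transfer}
Suppose that \eqref{H1} holds for some $t$. Then for $x\in B_1$ there is a linear map $\mu_x$ from these solutions to $\C^N$ such that
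\begin{equation}\label{reproduce}
u_1(x)-u_2(x)=\mu_x(u_2)\quad\text{for every pair},
\end{equation}
and whose norm satisfies
\begin{equation}\label{bound}
\int_{B_{1/3}}r^{2-n}\|\mu_x\|^2dx\le C+C\int_{B_{1/2}}r^{-n}\big(|h|^2+r^2|b_1-b_2|^2\big)dx.
\end{equation}
\end{lem}

\begin{proof}
Let $d_s$ be the distance of the metric $r_s^{-2}g_2$, $1\le s\le t$. It increases with $s$, and \eqref{H1} holds for each $s$. Consider the level set $\{d_s=1/2\}$. For the product of this metric with itself, Lemma \ref{distance} gives $D^2d_s\ge0$, and $D^2d_s\ge cr_s^2$ on $T$. If the metric in the variable $x$ is replaced by $r_s^{-2}g_1$, the space $T$ is unchanged, and the Hessian changes by $O(\eta r_s^2)$ by (A4). For small $\eta$ the level set is thus pseudoconvex, with $\varkappa$ a small multiple of $r_s^2$.

Apply Lemma \ref{sweep} in $B_1\times B_3$ with $\mathcal K=\{x_n\ge0,\ |x|\le1/4\}$. The solution needed to start is $G_2$ for $x_n<0$, and is given by Proposition \ref{initial} for $s=1$ and for $x_n\ge0$, $|x|>1/4$. We conclude that $K$ extends to $\{d_t>1/2\}$.

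Let $\theta(x,y)$ be a smooth cutoff, equal to $1$ for $d_t\le2/3$ and to $0$ for $d_t\ge3/4$. Define
\[
\mu_x(u)=\int(K-G_2)P_2(\theta u)\,dy=\int k(x,y)u(y)\,dy,\qquad k=-[Q,\theta](K-G_2).
\]
The term with $G_2$ contributes $-u(x)$, and $k=0$ for $x_n<0$. A change of cutoff changes $k$ by $Q$ applied to a function compactly supported in $\B_x$. The same is then true of its $x$-derivatives, and such terms annihilate all solutions. Locally in $x$ we may therefore take $\theta$ independent of $x$. Since $PK=0$, the function $u(x)+\mu_x(u)$ is annihilated by $P_1$. Unique continuation from $W$ now gives \eqref{reproduce}.

It also follows that $Pk$ represents the map $u\mapsto-(P_1-P_2)u(x)$, for almost every $x$. By interior estimates, this map has norm at most $C(r^{-2}|h|+r^{-1}|b_1-b_2|)$. In case (i) only the $C^1$ estimate is needed, as $h=0$.

Take $\chi\in C_0^\infty(B_{1/2})$ with $\chi=1$ near $\overline{B_{1/3}}$. Apply Theorem \ref{est} to $\tilde g$, $\tilde P_i$ and the kernel of the map $r^{\frac{n-2}2}u\mapsto\chi(x)r(x)^{\frac{n-2}2}\mu_x(u)$. In terms of the present norms it states that
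\[
\int r^{2-n}\|\chi\mu_x\|^2dx\le C\int r^{4-n}\|P(\chi k)\|^2dx,
\]
where the last norm is that of the map represented by $P(\chi k)$. The term $\chi Pk$ gives the integral in \eqref{bound}. The term $[P,\chi]k$ is supported where $x_n\ge0$ and $|x|\ge1/3$. There $r\ge c_1\eps$, and we may use the kernel of Proposition \ref{initial} with a fixed cutoff in $|x-y|$. Its contribution is bounded independently of $t$ and $\alpha$.
\end{proof}

\subsection{Proof of Theorem \ref{local}}

\emph{Case} (i). Here \eqref{H1} holds for all $t$. Constants form pairs, so $\mu_x$ annihilates them. As $u_2$ is $C^1$, \eqref{reproduce} gives $|u_1-u_2|\le Cr\|\mu_x\|$. The difference $b_1-b_2$ is bounded and vanishes for $x_n<0$, while $r\ge r(0)$ for $x_n\ge0$. Hence
\[
\int_{B_{1/3}}r_t^{-n}|u_1-u_2|^2dx\le Cr_t(0)^{2-n}.
\]
Let $t\to\infty$. By \eqref{lower}, $u_1=u_2$ in the part of $B_{1/3}$ where $n\phi>(n-2)\alpha$. This is a neighborhood of $0$, since $\phi(0)=\alpha$.

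\emph{Case} (ii). We show that \eqref{H1} and \eqref{H2} hold for all $t$. The coefficients of $P_{12}=P_1-P_2$ are smooth and vanish for $x_n\le0$. So for every $k$ the left sides of \eqref{H1} and \eqref{H2} are at most
\begin{equation}\label{flatness}
C_k\,\delta\max(x_n,0)^k,
\end{equation}
with $C_k$ independent of $\delta$. In particular both inequalities hold for $t=1$ if $\delta$ is small. Assume that they hold for some $t$. We shall prove them with an extra factor $1/2$ on the right. By continuity in $t$, this suffices.

The right side of \eqref{bound} is now bounded. For a pair, put $w=u_1-u_2-\mathsf mu_2$. Given $x$, choose a constant vector $e$ such that $u_2-U_2e$ vanishes to second order at $x$. By \eqref{gauge} and \eqref{reproduce}, $w(x)=\mu_x(u_2-U_2e)$, and hence $|w(x)|\le Cr^2\|\mu_x\|$. If instead $U_2e$ vanishes at $x$ and has a prescribed gradient there, we get $|m(x)|\le Cr\|\mu_x\|$. Therefore
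\begin{equation}\label{moments}
\int_{B_{1/3}}\big(r^{-n}|m|^2+r^{-n-2}|w|^2\big)dx\le C.
\end{equation}

By \eqref{slow}, $r$ is comparable to $r(x)$ on the ball $B(x,\varrho)$ with $\varrho=cr(x)^{1/\sigma}$. For a smooth function $f$, $|\beta|\le4$ and any large $k$,
\[
|\d^\beta f(x)|\le C_k\big(\varrho^{-|\beta|-n/2}\|f\|_{L^2(B(x,\varrho))}+\varrho^{k-|\beta|}\|f\|_{C^k}\big).
\]
The first factor is at most $Cr^{-1/10}$, and the last term is $O(r^{n+2})$ for large $k$. Thus in $B_{1/4}$, for $|\beta|\le2$,
\begin{equation}\label{pointwise}
|\d^\beta m|\le Cr^{\frac n2-\frac1{10}},\qquad|\d^\beta w|\le Cr^{\frac n2+\frac9{10}}.
\end{equation}

Fix finitely many pairs such that the $2$-jets of their second members span the kernel of $P_2$ at $0$, and hence on $B_3$ for small $\delta$. Let $S$ be any operator of order at most two. At each point there is then a matrix $\Xi$ such that the coefficients of $S-\Xi P_2$ are $O(\max|Su_2|)$, the maximum being over these pairs.

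First take $S=P_{12}$. Its principal part $hI$ is $g_2$-trace free, so $\Xi$ obeys the same bound. Since $P_{12}u_2=-P_1(w+\mathsf mu_2)$, we find
\begin{equation}\label{first}
|h|+|b_1-b_2|\le Cr^{\frac n2-\frac1{10}}.
\end{equation}
Next take $S=P_{12}+[P_2,\mathsf m]$. Its principal coefficient is the symmetrization in $j,k$ of
\[
h^{jk}I+2g_2^{jl}\d_lm^k-m^l\d_lg_2^{jk}+[b_2^j,m^k].
\]
By \eqref{gauge}, the real part of its matrix trace is exactly $Nh^{jk}$. For $\Xi P_2$ the corresponding tensor is a multiple of $g_2^{jk}$. As $h$ is trace free, $|h|\le C\max|Su_2|$. Expanding $P_1u_1=0$ gives $Su_2=-P_1w-P_{12}\mathsf mu_2$. By \eqref{pointwise} and \eqref{first},
\[
|h|\le C\big(r^{\frac n2+\frac9{10}}+r^{n-\frac15}\big)\le Cr^{\frac n2+\frac45}.
\]
Interpolating once more gives $|\d^\beta h|\le Cr^{\frac n2+\frac7{10}}$ in $B_{1/8}$ for $|\beta|\le4$. So in $B_{1/8}$, \eqref{H1} and \eqref{H2} hold with an extra factor $C_*r^{1/5}$, where $C_*$ does not depend on $t$ or $\alpha$.

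It remains to consider points with $x_n\ge0$ in two regions. If $\phi_0\le-2\alpha$, then \eqref{lens} and \eqref{lower} give $r\ge c\eps x_n^\sigma$. Here \eqref{flatness} gives the factor $1/2$, provided $\delta$ is small in terms of $\eps$. If $\phi_0>-2\alpha$, then $x_n+|x|^2\le2\alpha/c_0$, so $x\in B_{1/8}$ for small $\alpha$. Where $C_*r^{1/5}\le1/2$ we are done. Elsewhere $r\ge(2C_*)^{-5}$, while \eqref{flatness} is $O(\alpha)$. This gives the factor $1/2$ once $\alpha$ is small.

Hence \eqref{moments} holds for all $t$ and every pair. Letting $t\to\infty$ shows that $m$ and $w$ vanish in $B_{1/3}\cap\{\phi>0\}$. Thus $u_1=u_2$ there.\qed

\section{Uniqueness results}

\subsection{Exterior sources}

We begin with a reduction common to Theorems \ref{T1} and \ref{T2}. For Theorem \ref{T1}, let $P_j=c_j^{-1}\L_j$, and use the coordinates and frames of Proposition \ref{bdry} near a point of $\Gamma$. For Theorem \ref{T2}, let $P_j$ be as in \eqref{rough}, and use boundary normal coordinates. In small balls, the operators \eqref{rough} have invertible matrix solutions $V\in W^{2,p}\subset C^1$. Conjugation by $V$ brings them to the form \eqref{form}, up to sign. Thus they and their transposes have unique continuation.

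Attach to $M_j$ the cap $O=\{-\chi(x')<x_n<0\}$, where $\chi\ge0$ is a small smooth function whose positivity set is a ball. This gives manifolds $\hat M_j$ with smooth boundary. Extend both operators to $O$ in the same way. For Theorem \ref{T1} this can be done smoothly. For Theorem \ref{T2} we extend $g$ smoothly and $X_j,q_j$ by zero.

Adding the same potential from $C_0^\infty(O)$ to both operators, we may assume that both Dirichlet problems are invertible. Indeed they have index zero. If one is not invertible, take nonzero elements $u,v$ of its kernel and of the kernel of its transpose. By unique continuation there is a matrix $q'\in C_0^\infty(O)$ with $\int vq'u\ne0$. Adding a small nonzero multiple of $q'$ lowers the dimension of this kernel, and does not raise that of the other. We repeat this finitely many times.

Let $G_j$ be the inverses, and fix a ball $\omega\Subset O$. For $f\in C_0^\infty(\omega)$ put $u_j^f=G_jf$. The restriction of $u_1^f$ to $M_1$ has boundary values supported in $\Gamma$. By hypothesis some solution on $M_2$ has the same Cauchy data. Pasting it to $u_1^f|_O$ solves the Dirichlet problem on $\hat M_2$, and so yields $u_2^f$. Consequently $u_1^f=u_2^f$ in $O$, and the two have the same Cauchy data on $\Gamma$.

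For $z\in\hat M_j$ define $\ev_zf=u_j^f(z)$ if $z$ is an interior point, and $\ev_zf=\nabla_\nu u_j^f(z)$ if it is a boundary point. Let $\N_j(z)=\ker\ev_z$.

\begin{lem}\label{runge}
{\rm(a)} For $z\ne z'$, the map $(\ev_z,\ev_{z'})$ is onto.

{\rm(b)} At an interior point outside $\overline\omega$, the $1$-jet of $u_j^f$ is arbitrary.

{\rm(c)} If the coefficients are smooth, every $2$-jet annihilated by $P_j$ occurs at such a point. At a boundary point, the $1$-jet of $\nabla_\nu u_j^f|_{\d\hat M_j}$ is arbitrary.
\end{lem}

\begin{proof}
Let $\Lambda$ be a linear functional on the jets in question which annihilates all $u_j^f$. Then $v=\Lambda\circ G_j$ solves the transposed equation in the interior away from one or two points, and vanishes in $\omega$. By unique continuation it vanishes in the interior away from these points.

In (a) and (b), $v\in L^{p'}$, because $G_j$ maps $L^p$ to $W^{2,p}\subset C^1(\hat M_j)$. So $v=0$ and $\Lambda=0$. In (c), continuity gives $\Lambda G_jf=0$ for every smooth $f$ vanishing to infinite order at the point and at the boundary. Solving a Cauchy problem in formal power series, we can realize each jet in (c) by a smooth $u$ with zero boundary values for which $P_ju$ is such an $f$. Hence $\Lambda$ vanishes on all these jets.
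\end{proof}

By (a), $z\mapsto\N_j(z)$ is injective. Given $x_0\in\hat M_1$ and $y_0\in\hat M_2$, choose $N$ sources on whose span both $\ev_{x_0}$ and $\ev_{y_0}$ are invertible. A generic choice works. Let $V_j$ be the matrix of the corresponding solutions, and put
\[
R_j^f=V_j^{-1}u_j^f.
\]
These quotients are continuous near $x_0$ and $y_0$. For smooth coefficients they are smooth up to the boundary, as one sees by dividing $V_j$ and $u_j^f$ by a boundary defining function. Near these points, $\N_1(x)=\N_2(y)$ if and only if $R_1^f(x)=R_2^f(y)$ for all $f$. It follows that
\[
\{(x,y)\,;\,\N_1(x)=\N_2(y)\}
\]
is the graph of a homeomorphism $\Psi$ between closed subsets of $\hat M_1$ and $\hat M_2$. It is the identity on $\overline O$. If $x$ and $\Psi(x)$ are interior points, then
\begin{equation}\label{match}
u_1^f(x)=F(x)u_2^f(\Psi(x)),\qquad F=V_1(V_2\circ\Psi)^{-1},
\end{equation}
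and this identity determines $F(x)$.

We record one more fact for the end of both proofs.

\begin{lem}\label{robin}
If a Cauchy data set $\mathcal C_\Gamma$ is invariant under $(f,h)\mapsto(f,h+\theta f)$ for a bounded matrix function $\theta$ on $\Gamma$, then $\theta=0$.
\end{lem}

\begin{proof}
We have $(0,\theta f)\in\mathcal C_\Gamma$ for all $f$ in a subspace of finite codimension in $C_0^\infty(\Gamma)$. The Dirichlet kernel has finite dimension, so multiplication by $\theta$ has finite rank.
\end{proof}

\subsection{Recovering a smooth operator}

\begin{proof}[Proof of Theorem \ref{T1}]
Sufficiency follows from \eqref{conf}. For necessity, consider the interior points of $\hat M_1$ near which $\Psi$ is defined and is a local diffeomorphism into the interior of $\hat M_2$. Let $W$ be the component of this open set containing $O$.

\emph{The operators on $W$.} By \eqref{match} and Lemma \ref{runge}(c), $P_1$ and the operator obtained by transporting $P_2$ annihilate the same $2$-jets off $\overline\omega$. They therefore differ by a matrix factor on the left. Their principal symbols are scalar, so in $W$
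\begin{equation}\label{intertwine}
P_1F\Psi^*=cF\Psi^*P_2
\end{equation}
with a smooth function $c>0$, and $\Psi$ is conformal.

Use \eqref{intertwine} to identify the two operators on $W$. Then $G_1$ and $G_2$ are both left inverses on $C_0^\infty(W)$. For a test function $\zeta$ in $W$, the functional $f\mapsto\int\zeta(G_1-G_2)f$ thus solves the transposed equation in $W$. It vanishes in $\omega$, hence in $W$. So $G_1f=G_2f$ in $W$ whenever $\supp f\subset W$.

\emph{Interior points do not correspond to boundary points.} Let $x_0\in\overline W\setminus O$ and $y_0=\Psi(x_0)$. At an interior point outside $\overline\omega$, $dR_j^f$ is arbitrary by Lemma \ref{runge}(b). At a boundary point, its tangential part is arbitrary by (c). Its normal part vanishes, since the equation $P_j(V_jR_j^f)=0$ reduces there to $\d_\nu V_j\,\d_\nu R_j^f=0$.

Suppose that $x_0$ is an interior point and $y_0$ a boundary point, and let $x_k\to x_0$ in $W$. Write $d\Psi(x_k)=s_kO_k$, with $s_k>0$ and $O_k$ an isometry. Then
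\[
dR_1^f(x_k)=s_k\,dR_2^f(\Psi(x_k))\,O_k.
\]
Choosing $f$ with $dR_2^f(y_0)\ne0$ shows that $s_k$ is bounded. Along a subsequence $O_k\to O_\infty$, and every $dR_1^f(x_0)$ annihilates $O_\infty^{-1}\nu$. This is a contradiction. The opposite case is symmetric.

\emph{$W$ is the whole interior.} Otherwise some coordinate ball in $W$ has on its boundary an interior point $x_0\notin W$. Then $y_0=\Psi(x_0)$ is an interior point outside $O$. For a generic choice of $n$ sources, the real parts of the first components of $R_j^f$ are coordinates at both $x_0$ and $y_0$. In these coordinates $\Psi$ is the identity on its domain. So $\Psi$, $F$ and $c$ extend smoothly from the ball to a neighborhood of $x_0$.

Transport $P_2$ and $G_2$ by these extensions, and straighten the boundary of the ball. Then (L) holds, and the $(u_1^f,u_2^f)$ are pairs. By Lemma \ref{runge}(c), Theorem \ref{local}(ii) applies. It shows that $\Psi$ is defined and is a local diffeomorphism near $x_0$. Thus $x_0\in W$, a contradiction. By symmetry, $\Psi:\hat M_1\to\hat M_2$ is a homeomorphism, and is a conformal diffeomorphism of the interiors.

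\emph{The boundary.} Near a boundary point and its image, choose $f$ such that $dR_j^f\ne0$ for $j=1,2$. In the interior, $\Psi$ is an isometry between the metrics $|dR_j^f|^2_{g_j}g_j$, which are smooth up to the boundary. So $d\Psi$ is bounded. The transformation law for Christoffel symbols expresses $\d^2\Psi$ through $\Psi$ and $d\Psi$, and inductively bounds all derivatives. Hence $\Psi$ and likewise $\Psi^{-1}$ are smooth up to the boundary. As $V_1$ and $V_2\circ\Psi$ are smooth invertible multiples of a boundary defining function, $F$ is also smooth and invertible up to the boundary.

On $\overline O$, $\Psi$ and $F$ are the identity, so $\Psi(M_1)=M_2$. At $z\in\Gamma\setminus\overline O$, the two maps $\ev_z$ coincide, whence $\Psi(z)=z$. The metrics induced on $\Gamma$ agree by Proposition \ref{bdry}. So $d\Psi$ preserves the unit normal there, and the normal derivative of \eqref{match} gives $F(z)=I$.

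Absorbing the factors $c_j$ into $c$, we have $\L_1F\Psi^*=cF\Psi^*\L_2$ on $M_1$. The principal symbols give $\Psi^*g_2=cg_1$, so $c=1$ on $\Gamma$. Put $J=c^{\frac{n-2}4}F^{-1}$. By \eqref{conf}, $J^*\L_2=\L_{cg_1,A_1,(q_1)_c}$, which gives the formulas for $A_2$ and $q_2$. Finally, the map $u_2\mapsto F\Psi^*u_2$ adds $\frac{n-2}4(\d_\nu c)u_2$ to the Neumann data. Lemma \ref{robin} gives $(n-2)\d_\nu c=0$ on $\Gamma$.
\end{proof}

\subsection{Recovering nonsmooth lower order terms}

\begin{proof}[Proof of Theorem \ref{T2}]
Now $\hat M_1=\hat M_2=\hat M$. Let $W$ be the largest connected open subset of the interior which contains $O$ and on which $\N_1(x)=\N_2(x)$. There $u_1^f=Fu_2^f$, with $F=V_1V_2^{-1}\in W^{2,p}_{\rm loc}$. Near any interior point outside $\overline\omega$,
\[
V_j^{-1}P_jV_j=-\Delta_g+b_j\cdot\nabla
\]
with $b_j$ bounded, and this operator annihilates $R_j^f$. In $W$ we have $R_1^f=R_2^f$, and the gradients of these functions are arbitrary. Hence $b_1=b_2$ almost everywhere in $W$, that is, $P_1F=FP_2$. As in the previous proof, $G_1f=FG_2F^{-1}f$ in $W$ when $\supp f\subset W$.

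If $W$ were not the whole interior, we could again choose a ball in $W$ touching an interior point $x_0\notin W$. Theorem \ref{local}(i) applies to $-V_j^{-1}P_jV_j$ and $-V_j^{-1}G_jV_j$. It gives $R_1^f=R_2^f$ near $x_0$ for all $f$, a contradiction.

Thus $P_1F=FP_2$ in the interior. In terms of coefficients,
\[
2\nabla F=X_1F-FX_2,\qquad\Delta_gF=X_1\cdot\nabla F+q_1F-Fq_2.
\]
The first equation and Gronwall's inequality show that $F$ and $F^{-1}$ are Lipschitz up to the boundary. The second gives $\Delta_gF\in L^p$, so $\d_\nu F$ is a bounded function on $\d M$. We have $F=I$ on $\overline O$. On the rest of $\Gamma$, $\d_\nu u_2^f=\d_\nu u_1^f=F\d_\nu u_2^f$, so $F=I$ there too by Lemma \ref{runge}(a). Lemma \ref{robin} gives $\d_\nu F=0$ on $\Gamma$. If $X_1=X_2$, then $|\nabla(F-I)|\le C|F-I|$. Hence $F=I$ and $q_1=q_2$.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Corollary \ref{C1}]
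With $w=c^{\frac{n-2}4}$, the relation between the potentials is $\Delta_{g_1}w+k(1-c)w=0$. If $n=2$, this says that $c=1$. If $n\ge3$, it gives $|\Delta_{g_1}(w-1)|\le C|w-1|$. As $w-1$ has zero Cauchy data on $\Gamma$, $w=1$ by unique continuation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
Adding to $A_j$ the differential of a $C^{1,1}$ function vanishing on $\d M$, we may assume $A_j(\nu)=0$. Theorem \ref{T2} then gives
\[
\L_{g,A_2,q_2}=F^{-1}\L_{g,A_1,q_1}F=\L_{g,A_1-iF^{-1}dF,q_1}.
\]
So $A_1-A_2=iF^{-1}dF$ is closed, and $q_1=q_2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C3}]
Let $\gamma_1,\gamma_2$ have the same data, and put $P_j=-\Delta_g-\nabla\log\gamma_j$. A solution in $H^1$ differs from the harmonic function with the same boundary values by an element of $H^2$. Hence $\gamma_1-\gamma_2$ times the DN map of $\Delta_g$, localized to $\Gamma$, is compact from $H^{1/2}$ to $H^{-1/2}$. That DN map is elliptic of order $1$, so $\gamma_1=\gamma_2$ on $\Gamma$, and Theorem \ref{T2} applies. Applying $P_1F=FP_2$ to the constant $1$ shows that $F-1$ is a solution with zero Cauchy data on $\Gamma$. Thus $F=1$, $\nabla\log\gamma_1=\nabla\log\gamma_2$, and $\gamma_1=\gamma_2$.
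\end{proof}

\begin{proof}[Proof of Corollary \ref{C4}]
Suppose that $V\in L^\infty(M)$ annihilates all the products. Let $Z$ be the Dirichlet kernel of $-\Delta_g+q_1$. Given $u_2$, the function $Vu_2$ annihilates $Z$. So there is $w\in H^2\cap H_0^1$ with $(-\Delta_g+q_1)w=-Vu_2$. By Green's formula, $\d_\nu w$ annihilates the boundary values of all $u_1$. These include every $f\in C_0^\infty(\Gamma)$ annihilated by $\d_\nu Z$. Subtracting an element of $Z$ from $w$, we get $\d_\nu w|_\Gamma=0$. The correspondence $(u_1,u_2)\mapsto(u_1+w,u_2)$ shows that the potentials
\[
\begin{pmatrix}q_1&0\\0&q_2\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}q_1&V\\0&q_2\end{pmatrix}
\]
have the same Cauchy data on $\Gamma$. By Theorem \ref{T2}, $V=0$.
\end{proof}

\section{Boundary determination}

It remains to prove the following result, which allowed us to attach a common smooth cap. The method is that of \cite{LeU}, and the scalar case with $n\ge3$ is treated in \cite[Section 8]{DKSU}.

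\begin{prop}\label{bdry}
In the setting of Theorem \ref{T1}, let $\mathcal C_\Gamma(\L_1)=\mathcal C_\Gamma(\L_2)$. Then $g_1$ and $g_2$ induce the same metric on $\Gamma$. There are smooth functions $c_j>0$ on $M_j$, equal to $1$ on $\d M_j$, with the following property. Near each point of $\Gamma$ there are coordinates and frames, agreeing on $\Gamma$, in which $c_1^{-1}\L_1$ and $c_2^{-1}\L_2$ agree to infinite order on $\Gamma$, and the boundary operators $\nabla^{A_1}_\nu$ and $\nabla^{A_2}_\nu$ coincide.
\end{prop}

\begin{proof}
Let Greek indices be tangential. Multiplying a metric by $e^{2a(x')x_n^k}$, $k\ge1$, changes its boundary normal coordinates by $O(x_n^{k+1})$. In the new coordinates, $g_{\alpha\beta}$ is multiplied by $1+2ax_n^k$, up to $O(x_n^{k+1})$. By induction and Borel's lemma, we can thus choose $c_j$ so that $\d_n\det(g_{\alpha\beta})$ vanishes to infinite order at the boundary, in normal coordinates for $c_jg_j$. We use these coordinates, and write $g_j$ for $c_jg_j$. An ordinary differential equation in $x_n$ extends a common frame on $\Gamma$ so that
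\[
-c_j^{-1}\L_j=\d_n^2+L_j,\qquad L_j=g_j^{\alpha\beta}\d_\alpha\d_\beta+b_j^\alpha\d_\alpha+b_j^0.
\]
On $\Gamma$ we have $\nabla^{A_j}_\nu=-\d_n+\theta_j$, with a smooth matrix $\theta_j$.

We work modulo smoothing operators. There is a smooth family $B_j(x_n)$ of classical tangential pseudodifferential operators of order $1$, with principal symbol $|\xi|_{g_j}I$, such that $\d_nB_j-B_j^2=L_j$. For any $H^1$ solution, $(\d_n+B_j)u$ is smooth at the boundary. These are \cite[Propositions 1.1 and 1.2]{LeU}, whose proofs apply to systems because the principal symbol is scalar.

Any $f\in H^{1/2}$ with compact support in the chart becomes the boundary value of a solution after adding a smooth function supported in the chart. Equality of the Cauchy data therefore implies that $B=B_1-B_2$ satisfies $B(0)=\theta_2-\theta_1$. In particular the metrics agree on $\Gamma$. With $L=L_1-L_2$ we have
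\begin{equation}\label{riccati}
\d_nB=B_1B+BB_2+L.
\end{equation}

We claim that $\d_n^kB(0)=0$ for all $k$. Otherwise let $k$ be the least index for which $T=\d_n^kB(0)\ne0$. If $k\ge1$, \eqref{riccati} gives $\d_n^iL(0)=0$ for $i<k-1$, and $T=\d_n^{k-1}L(0)$. So for every $k$, $T$ is a differential operator. All derivatives of $B$ have order at most $1$.

Write $\sigma_i$ for the symbol of order $i$ at $x_n=0$. The terms of order $2$ in the $k$th derivative of \eqref{riccati} give
\[
2|\xi|\sigma_1(T)+\sigma_2(\d_n^kL)=0.
\]
The first term is odd in $\xi$ and the second is even, so both vanish. Thus $T$ is multiplication by a matrix, and $g_1-g_2=O(x_n^{k+1})$. The terms of order $1$ give $\sigma_1(\d_n^{k+1}B)=2|\xi|T+\sigma_1(\d_n^kL)$. The terms of order $2$ in the next derivative of \eqref{riccati} then give
\[
4|\xi|^2T+2|\xi|\sigma_1(\d_n^kL)+\sigma_2(\d_n^{k+1}L)=0.
\]
The even part is $4|\xi|^2T=\d_n^{k+1}(g_1^{\alpha\beta}-g_2^{\alpha\beta})\xi_\alpha\xi_\beta I$. The determinants of the two metrics agree to infinite order, so the quadratic form on the right is trace free. Hence $T=0$, a contradiction.

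The claim gives $\theta_1=\theta_2$. By \eqref{riccati}, $L$ vanishes to infinite order on $\Gamma$.
\end{proof}

\appendix
\section{Riemannian geometry}

\begin{lem}\label{distance}
Let $y$ lie outside the cut locus of $x\neq y$. Suppose that the sectional curvature along the minimizing geodesic is at most $-\kappa$, where $0<\kappa\le1$. Then the Hessian of the distance $d$ on the product satisfies $D^2d\ge0$ at $(x,y)$. Moreover $D^2d\ge c\kappa$ on $\ker d_xd\times\ker d_yd$, where $c>0$ depends only on $d(x,y)$.
\end{lem}

\begin{proof}
Let $J$ be the normal part of the Jacobi field with end values $a$ and $b$. The second variation formula gives
\[
D^2d\big((a,b),(a,b)\big)\ge\int_0^{d(x,y)}\big(|J'|^2+\kappa|J|^2\big)\,ds.
\]
The $H^1$ norm of $J$ controls its end values.
\end{proof}

\begin{lem}\label{negative}
Let $\phi$ be a Carleman weight for $g$ on a compact set. There is $\lambda>0$ such that the metric $e^{2f(\phi)}g$ has sectional curvature at most $-e^{-2f(\phi)}$ whenever $f'\ge\lambda$ and $f''\ge0$. The same $\lambda$ works for all metrics $C^2$-close to $g$, and for all functions $\phi+\text{\rm const}$.
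\end{lem}

\begin{proof}
For a plane $\pi$, let $\nabla\phi^\perp$ be the part of $\nabla\phi$ orthogonal to $\pi$. The sectional curvatures $K_g$ and $\tilde K$ of the two metrics satisfy
\[
e^{2f}\tilde K(\pi)=K_g(\pi)-f'\tr_\pi D^2\phi-f''|\nabla\phi-\nabla\phi^\perp|^2-f'^2|\nabla\phi^\perp|^2.
\]
The Carleman condition says that $\tr_\pi D^2\phi>0$ when $\nabla\phi^\perp=0$. By compactness, $\tr_\pi D^2\phi+\lambda|\nabla\phi^\perp|^2\ge c>0$ for all $\pi$ and all large $\lambda$. The right side is then at most $K_g(\pi)-c\lambda$.
\end{proof}

\begin{lem}\label{normal}
Assume {\rm(A1)} and {\rm(A2)}. In normal coordinates at $x$ given by an orthonormal frame, $g_{ij}-\delta_{ij}$ and $J_j-\d_j$ are $O(\eta r)$ in $C^\infty$ on the closed unit ball. Their horizontal derivatives of any positive order, with respect to $x$ and the frame, are $O(\eta r^2)$ in $C^\infty$.
\end{lem}

\begin{proof}
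Here $J_j$ is extended to the ball by the same Jacobi field construction. Let $\mathsf R(v)$ be the curvature tensor at $\exp_xv$, written in the radially parallel frame. The metric, the fields $J_j$ and the infinitesimal rotation of this frame solve linear ordinary differential equations along rays, with coefficients $\mathsf R$ and fixed initial values. When $\mathsf R=0$ they take their Euclidean values.

A derivative of $\mathsf R$, in $v$ or in a horizontal direction, has two terms. One is $DR$ evaluated on a Jacobi field. The other is $R$ acted on by the rotation of the frame, which is an integral of $R$. Inductively, each term in a derivative of positive order contains either some $D^kR$ with $k\ge1$, or two factors $R$. It is therefore $O(\eta r^2)$, while $\mathsf R=O(\eta r)$. Differentiating the ordinary differential equations gives the result.
\end{proof}

\begin{thebibliography}{99}

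\bibitem{AGTU} P.~Albin, C.~Guillarmou, L.~Tzou, G.~Uhlmann, \textit{Inverse boundary problems for systems in two dimensions}, Ann. Henri Poincar\'e, \textbf{14} (2013), 1551--1571.
\bibitem{BLU} L.~Busch, T.~Liimatainen, G.~Uhlmann, \textit{Density of products of solutions and the linearized Calder\'on problem in an analytic background}, preprint (2026), arXiv:2610.19288.
\bibitem{Ca} A.~P.~Calder\'on, \textit{On an inverse boundary value problem}, Seminar on Numerical Analysis and its Applications to Continuum Physics, Rio de Janeiro (1980), 65--73.
\bibitem{CR} P.~Caro, K.~M.~Rogers, \textit{Global uniqueness for the Calder\'on problem with Lipschitz conductivities}, Forum Math. Pi, \textbf{4} (2016), e2.
\bibitem{CLLT} C.~I.~C\^arstea, T.~Liimatainen, Y.-H.~Lin, W.~Trad, \textit{The conformal Poisson embedding method for the anisotropic Calder\'on problem with a potential}, preprint (2026), arXiv:2610.13592.
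\bibitem{Ce} M.~Ceki\'c, \textit{Calder\'on problem for systems via complex parallel transport}, arXiv:2309.09348.
\bibitem{CKSU} M.~Ceki\'c, K.~Krupchyk, S.~K.~Sahoo, G.~Uhlmann, \textit{The anisotropic Calder\'on problem for Riemannian metrics at high fixed frequency}, preprint (2026), arXiv:2610.01280.
\bibitem{CJLT} L.~Chen, Y.~Jiang, H.~Liu, L.~Tao, \textit{Determining Schr\"odinger potentials on Riemannian manifolds}, preprint (2026), arXiv:2609.18711.
\bibitem{CJLT2} L.~Chen, Y.~Jiang, H.~Liu, L.~Tao, \textit{Determining $W^{1,n}$ conductivities for Calder\'on's problem in $\R^n$}, preprint (2026), arXiv:2610.01529.
\bibitem{DEHKN} T.~Daud\'e, A.~Enciso, B.~Helffer, N.~Kamran, F.~Nicoleau, \textit{A sharp regularity threshold for uniqueness in Riemannian Calder\'on-type problems}, preprint (2026), arXiv:2605.21705.
\bibitem{DKN} T.~Daud\'e, N.~Kamran, F.~Nicoleau, \textit{Non-uniqueness results for the anisotropic Calder\'on problem with data measured on disjoint sets}, Ann. Inst. Fourier, \textbf{69} (2019), 119--170.
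\bibitem{DKSU} D.~Dos Santos Ferreira, C.~E.~Kenig, M.~Salo, G.~Uhlmann, \textit{Limiting Carleman weights and anisotropic inverse problems}, Invent. Math., \textbf{178} (2009), 119--171.
\bibitem{DKSjU} D.~Dos Santos Ferreira, C.~E.~Kenig, J.~Sj\"ostrand, G.~Uhlmann, \textit{On the linearized local Calder\'on problem}, Math. Res. Lett., \textbf{16} (2009), 955--970.
\bibitem{DKLS} D.~Dos Santos Ferreira, Y.~Kurylev, M.~Lassas, M.~Salo, \textit{The Calder\'on problem in transversally anisotropic geometries}, J. Eur. Math. Soc., \textbf{18} (2016), 2579--2626.
\bibitem{GK} R.~Gabdurakhmanov, G.~Kokarev, \textit{On Calder\'on's problem for the connection Laplacian}, arXiv:2112.13419.
\bibitem{GT} C.~Guillarmou, L.~Tzou, \textit{Calder\'on inverse problem with partial data on Riemann surfaces}, Duke Math. J., \textbf{158} (2011), 83--120.
\bibitem{H} L.~H\"ormander, \textit{The Analysis of Linear Partial Differential Operators IV}, Springer-Verlag, 1985.
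\bibitem{IP} O.~Yu.~Imanuvilov, J.-P.~Puel, \textit{Global Carleman estimates for weak solutions of elliptic nonhomogeneous Dirichlet problems}, Int. Math. Res. Not. (2003), 883--913.
\bibitem{IUY} O.~Yu.~Imanuvilov, G.~Uhlmann, M.~Yamamoto, \textit{The Calder\'on problem with partial data in two dimensions}, J. Amer. Math. Soc., \textbf{23} (2010), 655--691.
\bibitem{KSU} C.~E.~Kenig, J.~Sj\"ostrand, G.~Uhlmann, \textit{The Calder\'on problem with partial data}, Ann. of Math., \textbf{165} (2007), 567--591.
\bibitem{LLS} M.~Lassas, T.~Liimatainen, M.~Salo, \textit{The Poisson embedding approach to the Calder\'on problem}, Math. Ann., \textbf{377} (2020), 19--67.
\bibitem{LaU} M.~Lassas, G.~Uhlmann, \textit{On determining a Riemannian manifold from the Dirichlet-to-Neumann map}, Ann. Sci. \'Ecole Norm. Sup., \textbf{34} (2001), 771--787.
\bibitem{LeU} J.~Lee, G.~Uhlmann, \textit{Determining anisotropic real-analytic conductivities by boundary measurements}, Comm. Pure Appl. Math., \textbf{42} (1989), 1097--1112.
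\bibitem{Liu} M.~Liu, \textit{Boundary measurements and unique continuation for scalar H\"older conductivities}, preprint (2026), arXiv:2612.10207.
\bibitem{O1} OpenAI, \textit{Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch}, preprint (24 September 2026), github.com/openai/math.
\bibitem{O2} OpenAI, \textit{Determination of a metric and a unitary connection from one boundary patch}, preprint (5 October 2026), github.com/openai/math.
\bibitem{PSU} G.~P.~Paternain, M.~Salo, G.~Uhlmann, \textit{Invariant distributions, Beurling transforms and tensor tomography in higher dimensions}, Math. Ann., \textbf{363} (2015), 305--362.
\bibitem{SU} J.~Sylvester, G.~Uhlmann, \textit{A global uniqueness theorem for an inverse boundary value problem}, Ann. of Math., \textbf{125} (1987), 153--169.
\bibitem{Ta} M.~E.~Taylor, \textit{Partial Differential Equations II}, Springer-Verlag, 1996.

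\end{thebibliography}
\end{document}
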